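\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newcommand{\R}{\mathbb R}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Classical electrons and nuclei]{Generic classical motions of electrons and nuclei exist for all time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study Newton's equations for any number of electrons and any number of moving point nuclei, interacting through Coulomb's law and gravity. Solutions may cease to exist in finite time. We prove that the initial data for which this happens are of first Baire category, for all but finitely many values of the gravitational constant in an explicit interval. Without gravity the same holds, unless some of the charges can rest in equilibrium.
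\end{abstract}
\maketitle

\section{Introduction and results}

Kato \cite{Ka} showed that the quantum dynamics of electrons and nuclei exists for all time. The classical counterpart is the statement that typical solutions of an $N$-body problem with $1/r$ potentials are global. Collisions are known to be rare \cite{Sa1,FK}. The difficulty lies in the non-collision singularities, which occur for gravitating bodies \cite{Xia,Xue}. They are improbable for four bodies \cite{Sa2}, and Quaschner \cite{Q} recently treated singularities whose non-colliding subsystems have at most four particles. The question for general $N$ heads Simon's list \cite{Si}, which also mentions the possibility of an \emph{open} set of singular initial data; see \cite{Ki} for the electrical case. Here we exclude such open sets for molecules and plasmas with arbitrarily many particles.

Let $N$ particles in $\R^3$ have masses $m_j$ and charges $q_j$. Their positions $x=(x_1,\dots,x_N)$ obey
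\begin{equation}\label{newton}
m_j\ddot x_j=\frac{\partial U}{\partial x_j},\qquad
U(x)=-\sum_{i<j}\frac{k_{ij}}{|x_i-x_j|},
\end{equation}
where $k_{ij}=q_iq_j-Gm_im_j$. Each particle is either an \emph{electron}, with $q_j=-1$ and $m_j=1$, or a \emph{nucleus}, with
\begin{equation}\label{nuclei}
1\le q_j\le120,\qquad m_j\ge1800\,q_j .
\end{equation}
All known nuclei satisfy \eqref{nuclei}. For the gravitational constant we assume
\begin{equation}\label{G}
0\le G\le G_0:=10^{-2}\min_j\,(q_j/m_j)^2 .
\end{equation}
Its physical value in these units is about $2.4\cdot10^{-43}$.

Let $X\subset\R^{3N}$ be the set of configurations without collisions, and let $\Gamma=X\times\R^{3N}$ be the space of states $(x,\dot x)$. A solution is \emph{global} if it exists in $X$ for all $t\in\R$.

\begin{thm}\label{main}
Fix any finite collection of electrons and nuclei. For all but finitely many $G\in[0,G_0]$, the initial data of global solutions of \eqref{newton} form a dense $G_\delta$ subset of $\Gamma$.

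A value of $G$ can be exceptional only if some two or more of the particles, taken by themselves, have a static equilibrium.
\end{thm}

\begin{remark}\
\begin{enumerate}
\item[(i)] For given particles the theorem covers all sufficiently small $G>0$. It covers $G=0$ if no subset of the charges has an equilibrium. That is a real restriction: the charges $4,-1,4$, equally spaced on a line, are in equilibrium.
\item[(ii)] The statement concerns Baire category. We do not prove that the singular data have measure zero. Nor do we treat purely gravitating bodies, for which Assumption~\ref{as}(ii) below fails.
\end{enumerate}
\end{remark}

\noindent{\bf Notation.}
Configuration spaces carry the scalar product $\langle x,x'\rangle=\sum m_jx_j\cdot x_j'$. The norm $\|\cdot\|$, the gradient $\nabla$ and the symplectic form on $\Gamma$ refer to it. A subset of a symplectic manifold is \emph{negligible} if it is covered by countably many symplectic $C^1$ submanifolds of codimension two. Locally, such a submanifold is a set $\{f_1=f_2=0\}$ with Poisson bracket $\{f_1,f_2\}\ne0$. The letters $c,C$ denote positive constants.

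\section{The abstract theorem}

Only two properties of the particles are used. Let $m_j>0$ and $k_{ij}\in\R$ be arbitrary. For $I\subset\{1,\dots,N\}$, let $U_I$ be the sum in \eqref{newton} restricted to $i,j\in I$. It is a function on the collision-free configurations in $\R^{3|I|}$.

\begin{assump}\label{as}\
\begin{itemize}
\item[(i)] If $|I|\ge2$, then $U_I$ has no critical point.
\item[(ii)] If $|I|\ge3$ and $\lambda>0$, then the Hessian of $U_I+\frac\lambda2\|x\|^2$ has a negative eigenvalue at each of its critical points.
\end{itemize}
\end{assump}

The critical points in (ii) are the \emph{central configurations}. Part (i) implies that all $k_{ij}\neq0$.

\begin{thm}\label{abstract}
Under Assumption~\ref{as}, the initial data of global solutions of \eqref{newton} form a dense $G_\delta$ subset of $\Gamma$.
\end{thm}

\begin{proof}
The data whose solutions exist on $[0,T]$ form an open set, which is dense by Proposition~\ref{dense} below. The same holds for $[-T,0]$ by time reversal. Now apply Baire's theorem.
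\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assumption~\ref{as}(ii) is Proposition~\ref{cc} below. For (i), write $U_I=GV_1-V_2$, where
\[
V_1=\sum\frac{m_im_j}{|x_i-x_j|}>0,\qquad V_2=\sum\frac{q_iq_j}{|x_i-x_j|}.
\]
By homogeneity $U_I$ vanishes at its critical points. If there is one, $G$ is therefore a critical value of the smooth semialgebraic function $V_2/V_1$. Such a function has finitely many critical values \cite[Chapter~9]{BCR}.
\end{proof}

\section{The central configurations}

\begin{prop}\label{cc}
For electrons and nuclei, \eqref{nuclei} and \eqref{G} imply Assumption~\ref{as}(ii).
\end{prop}

\begin{proof}
By \eqref{G}, we have $0.99\le k_{ij}/(q_iq_j)\le1.01$ for all $i\ne j$. Let $x$ be a critical point of $f=U_I+\frac\lambda2\|x\|^2$. After scaling, $\lambda=1$. The centre of mass is $0$, and $U_I(x)=\|x\|^2>0$, so $I$ contains particles of both kinds.

\smallskip
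\noindent{\bf Case 1.} \emph{One nucleus.}
Let $z_i$ be the positions of the electrons relative to the nucleus. Since $\|x\|^2=(\sum m_j)^{-1}\sum_{i<j}m_im_j|x_i-x_j|^2$ when the centre of mass is $0$, we can write
\[
f=\sum_i\phi(|z_i|)+\sum_{i<j}\psi(|z_i-z_j|^2),\qquad \phi''>0,\quad\psi'>0>\psi''.
\]
The electrons do not all lie on one ray. If they did, the equation $\nabla f=0$ would give $\phi'>0$ at the innermost and $\phi'<0$ at the outermost electron, contrary to $\phi''>0$.

We test with the conformal vector fields of the sphere, as in the theory of harmonic maps \cite{Xin}. Put $n_i=z_i/|z_i|$. For a unit vector $e$, move each $z_i$ uniformly along a great circle with initial velocity $v_i=|z_i|(e-(e\cdot n_i)n_i)$. Summed over an orthonormal basis of vectors $e$, the initial accelerations are $-2z_i$. Hence
\[
\sum_e\big(|z_i-z_j|^2\big)''=2\sum_e|v_i-v_j|^2-4|z_i-z_j|^2=-4|z_i||z_j|(1-n_i\cdot n_j)^2 .
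\]
As $\psi'>0>\psi''$, it follows that $\sum_ef''<0$.

\smallskip
\noindent{\bf Case 2.} \emph{At least two nuclei.}
Let $D$ be the Hessian form of $U_I$ at $x$, and suppose that $D\ge-1$. We first show that the electrons are then well separated. We have $D(v)=\sum(v_i-v_j)\cdot T_{ij}(v_i-v_j)$ with symmetric traceless matrices $T_{ij}$. Let $e\times v=(e\times v_i)_{i\in I}$. Then
\[
\sum_eD(e\times v)=-D(v),\qquad\sum_e\|e\times v\|^2=2\|v\|^2 .
\]
Thus $-1\le D\le2$, so $D-\frac12$ has norm at most $\frac32$. Its matrix element between displacements of $x_i$ and of $x_j$ along $x_i-x_j$ gives
\begin{equation}\label{sep}
|x_i-x_j|^3\ge\tfrac43|k_{ij}|(m_im_j)^{-1/2}.
\end{equation}

Let $a$ be a nucleus farthest from the origin. Put $\rho=|x_a|>0$ and $b=(m_a/q_a)^{1/3}>12$. Let $Q\ge1$ be the total charge of the other nuclei, and let $R$ be the largest distance of an electron from the origin.

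The outermost electron is pushed outwards by the other electrons. If $R>\rho$, its radial equation therefore gives $R\le1.01(Q+120)(R-\rho)^{-2}$. In any case,
\begin{equation}\label{R}
R\le\rho+5Q^{1/3}.
\end{equation}
By \eqref{sep}, the balls of radius $\frac12$ around the electrons are disjoint. At most one electron is closer than $\frac12$ to $x_a$, and \eqref{sep} gives $|x_i-x_a|^{-2}\le b$ for it. For the others we use that $|y-x_a|^{-2}$ is subharmonic off $x_a$. This yields
\[
\sum_{\text{electrons}}|x_i-x_a|^{-2}\le b+\frac6\pi\int_{|y|\le R+1/2}\frac{dy}{|y-x_a|^2}\le b+24R+12 .
\]
Any other nucleus $j$ satisfies $x_a\cdot(x_a-x_j)\ge\frac12|x_a-x_j|^2$ and $|x_a-x_j|\le2\rho$. The radial equation for $a$, divided by $q_a$, thus gives
\[
b^3\rho+\frac{0.99\,Q}{4\rho^2}\le1.01\,(b+24R+12).
\]
With \eqref{R} and $Q\ge1$ we get
\[
0.98\,b^3\rho+0.24\,Q\rho^{-2}\le(1.01\,b+134)\,Q^{1/3}.
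\]
By the arithmetic--geometric mean inequality the left side is at least $1.15\,b^2Q^{1/3}$. This is impossible for $b\ge12$.
\end{proof}

From now on we assume only Assumption~\ref{as}.

\section{The binary collisions}

We need complete Hamiltonian flows which approximate \eqref{newton}, also across binary collisions. Smoothing $U$ would not do, since nearly head-on pairs would then scatter through arbitrary angles. Instead we give each attracting pair a small magnetic monopole coupling. This amounts to using the Kustaanheimo--Stiefel system \cite{KuS} at a non-zero value of its conserved moment, as in \cite{IU}.

Let $\kappa:\mathbb C^2\to\R^3$ be the Hopf map, so that $|\kappa(u)|=|u|^2$. Let $P\to X$ be the torus bundle of points $(x,(u_{ij}))$ with $\kappa(u_{ij})=x_i-x_j$, where $i<j$ runs over the pairs with $k_{ij}<0$. Put $\vartheta_{ij}=2|u_{ij}|^{-2}(\mathrm iu_{ij})\cdot du_{ij}$, using the real scalar product. Write covectors on $P$ as $\langle p,dx\rangle+\sum\mu_{ij}\vartheta_{ij}$. With $m_{ij}$ the reduced mass, define
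\[
\mathcal H=\tfrac12\|p\|^2-U(x)+\sum\frac{\mu_{ij}^2}{2m_{ij}|x_i-x_j|^2}\qquad\text{on }T^*P .
\]
Along its flow $\dot x=p$, and the $\mu_{ij}$ are constant. If they all equal $\mu$, we call $x(t)$ a \emph{$\mu$-solution}. It solves \eqref{newton} with the extra pair forces
\[
\frac{\mu^2z}{m_{ij}|z|^4}\pm\mu\frac{\dot z\times z}{|z|^3},\qquad z=x_i-x_j .
\]
For $\mu>0$ the potential energy is bounded below and tends to $+\infty$ at collisions, so $\mu$-solutions are global. The magnetic force is orthogonal to $z$, and homogeneity gives
\begin{equation}\label{virial}
\tfrac d{dt}\langle x,\dot x\rangle\ge\tfrac12\|\dot x\|^2+\mathcal H .
\end{equation}

Consider one pair, with reduced mass $m$, coupling $k$ and relative position $z=\kappa(u)$. Let $w$ be the momentum conjugate to $u$, so that $w\cdot\mathrm iu=2\mu$, and put $r=|u|^2$. The internal energy is $h=(|w|^2/8m+k)/r$. Under an additional force $g$, and in the time $ds=dt/r$, the pair obeys
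\begin{equation}\label{KS}
u'=\frac w{4m},\quad w'=2hu+rD\kappa(u)^Tg,\quad h'=\frac{g\cdot D\kappa(u)w}{4m},\quad t'=r .
\end{equation}
These equations are polynomial, and the coefficient of $g$ is $O(|u|)$.

Several pairs may collide at once. A continuous regularization of such collisions is given in \cite{SL} for gravity. We need a $C^1$ version. Solutions will be followed backwards in time.

\begin{lemma}\label{binary}
Let $x$ solve \eqref{newton} on $(t_*,t_0]$, with $\int\|\dot x\|^2dt<\infty$. Suppose that in the limit $x(t_*)$ some pairs, but no three particles, coincide. For small $\tau>0$, the state at time $t_*+\tau$ has a neighbourhood $O$ with the following properties.
\begin{enumerate}
\item[(a)] If $\omega_n\to\omega\in O$ and $\mu_n\downarrow0$, the $\mu_n$-solutions with data $\omega_n$ converge uniformly on $[t_*-\tau,t_*+\tau]$ to a path $x_\omega$. Except at finitely many interior times, the velocities converge too and $x_\omega$ solves \eqref{newton}. At the exceptional times only disjoint pairs collide. Their internal energies, the velocities of their centres and the velocities of the other particles remain continuous.
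\item[(b)] The state of $x_\omega$ at time $t_*-\tau$ is a symplectic $C^1$ function of $\omega$. For almost every $\omega$ the path has no collision.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_\nu$ be the relative positions of the colliding pairs. Let $y$ collect their centres of mass and the other particles. Each pair obeys \eqref{KS} with a force $g_\nu$, and $\ddot y=g_0$. Near $x(t_*)$ each of these forces is a smooth function of $x$ plus a term $O(\mu(1+\|\dot x\|))$.

Along the given solution $\dot h_\nu=g_\nu\cdot\dot z_\nu$ is integrable. So $h_\nu$ converges, $k_\nu<0$, and $|w_\nu|$ has a positive limit. Since $u_\nu\to0$ and $w_\nu'\to0$, the first equation in \eqref{KS} shows that the collision is reached at a finite value of $s$. Hence $w_\nu$ has a non-zero limit.

\smallskip
\noindent{\bf A priori bounds.}
Multiply all the forces $g$ by a cut-off $\chi(t)$ with $|\dot\chi|\le2/\tau$, equal to $1$ for $t\ge t_*-\tau$ and to $0$ for $t\le t_*-2\tau$. Start each pair at $s=0$, $t=t_*+\tau$, and follow it for $-L\tau^{1/3}\le s\le0$, with $L$ a large constant.

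As long as $w_\nu$, $h_\nu$ and $\dot y$ stay near their limits along the given solution, $u_\nu$ is a bi-Lipschitz function of $s$. Then $|u_\nu|\le C\tau^{1/3}$, and
\begin{equation}\label{apriori}
|\dot z_\nu|\le Cr_\nu^{-1/2},\qquad\int r_\nu^{-1}dt\le C\tau^{1/3},\qquad\int r_\nu^{-5/4}dt\le C .
\end{equation}
The equations of motion then show that $w_\nu$, $h_\nu$ and $\dot y$ change by $O(\tau^{1/3})$. By continuity the bounds hold throughout, if $\tau$, $O$ and $\mu>0$ are small. For each pair, $t$ runs through an interval of length $O(\tau)$ which reaches beyond $t_*-2\tau$.

\smallskip
\noindent{\bf Comparison.}
Take two such solutions, with data $\omega,\tilde\omega$ and parameters $\mu,\tilde\mu$. Let $\Delta$ be the supremum of the differences of $(u_\nu,w_\nu,h_\nu)$ at equal $s$ and of $(y,\dot y)$ at equal $t$. Then $|t(s)-\tilde t(s)|\le C\tau^{2/3}\Delta$ for each pair. Let $\mathcal M(t)$ be $\tau^{-1/3}$ plus the Hardy--Littlewood maximal function of $\sum\tilde r_\nu^{-1/2}$, each term being extended by zero. Its $L^2$ norm on our time intervals is $O(\tau^{1/6})$, by \eqref{apriori}.

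Writing $z_\nu(t)-\tilde z_\nu(t)=\kappa(u_\nu(s))-\kappa(\tilde u_\nu(s))+\tilde z_\nu(\tilde t)-\tilde z_\nu(t)$, we find $\|x(t)-\tilde x(t)\|\le C\Delta\mathcal M(t)$. The same bound follows for the difference of the smooth parts of the cut-off forces at equal $s$. The coefficient of the force in \eqref{KS} is $O(|u|)$, and $|u|\,ds=r^{-1/2}dt$. Gronwall's inequality therefore gives
\[
\Delta\le C_\tau\big(|\omega-\tilde\omega|+\mu+\tilde\mu\big)+C\Delta\sum_\nu\int r_\nu^{-1/2}\mathcal M\,dt .
\]
The integrals are $O(\tau^{1/3})$, so for small $\tau$
\begin{equation}\label{lip}
\Delta\le2C_\tau\big(|\omega-\tilde\omega|+\mu+\tilde\mu\big).
\end{equation}
This proves the convergence in (a). In the limit each $u_\nu$ vanishes at most once. For the given solution this happens at $t_*$, so for small $O$ it happens near $t_*$ or not at all. The rest of (a) follows.

\smallskip
\noindent{\bf Differentiability.}
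Take two sequences of data which tend to $\omega$ and whose normalized differences converge. By \eqref{lip}, the difference quotients of $(u_\nu,w_\nu,h_\nu,t)$ and $(y,\dot y)$ for the limit paths are bounded. They are equicontinuous, since $r_\nu^{-1/2}\mathcal M$ is bounded in $L^{5/4}$. Along a convergent subsequence, the integrands in their integral equations converge pointwise off the collision times. By Vitali's theorem the limit solves the linearized equations. These have at most one solution, by the estimate which gave \eqref{lip}. So the map in (b) is strictly differentiable at every point, that is, $C^1$.

The function $\sum r_\nu^{-3/2}$ is integrable over the part of phase space where $x$, $\dot y$ and the $h_\nu$ are bounded. By Liouville's theorem, its time integral up to the first collision is finite for almost every $\omega$. At a collision this integral diverges, because $r_\nu$ vanishes like the power $2/3$ of the time. Hence the map in (b) agrees with the flow of \eqref{newton} on an open set of full measure. It is therefore symplectic.
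\end{proof}

Start from $\omega\in\Gamma$ at time $0$ and go backwards, continuing by Lemma~\ref{binary} whenever it applies. This defines the \emph{regularized solution} on a maximal interval $(t_*,0]$. Let $\Phi_t(\omega)$ be its state at time $-t$, provided that $-t>t_*$ is not a collision time. The lemma has two consequences.
\begin{itemize}
\item[(R1)] If $\omega_n\to\omega$ and $\mu_n\downarrow0$, the $\mu_n$-solutions converge locally uniformly on $(t_*,0]$ to the regularized solution. The velocities converge off the collision times.
\item[(R2)] The map $\Phi_t$ has an open domain, and it is $C^1$ and symplectic. Almost every point of its domain gives a solution without collisions on $[-t,0]$.
\end{itemize}

\section{The multiple collisions}

Let $\mathcal S$ be the set of $\omega\in\Gamma$ whose regularized solution satisfies
\[
t_*>-\infty\qquad\text{and}\qquad\int_{t_*}^0\|\dot x\|^2dt<\infty .
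\]

\begin{prop}\label{multiple}
The set $\mathcal S$ is negligible.
\end{prop}

We show that these solutions emerge from a central configuration. A negative direction of the Hessian then constrains both a position and its conjugate momentum. The asymptotic analysis follows Sundman's classical argument, with changes because $U$ has no sign; see \cite{DQ} for related recent work. For the convergence of the shape we use the Lyapunov function of Haraux and Jendoubi \cite{HJ}. The gravitational case is treated in \cite{MM,WY}.

\begin{proof}
Let $\omega\in\mathcal S$, and shift time so that $t_*=0$. The limit $x(0)$ exists. Group the particles into clusters according to their limit positions. Some cluster has more than one particle, since otherwise the solution could be continued. Let $y$ be the centres of mass of the clusters, $z$ all the internal coordinates, and $W(z)$ the sum of the $U_I$ over the clusters. For small $t$,
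\[
\ddot z=\nabla W(z)+g(z,y),\qquad\ddot y=g_0(z,y),
\]
with $g,g_0$ smooth. Put $r=\|z\|$ and $K=\frac12\|\dot z\|^2$. The energy $h=K-W$ is continuous at binary collisions and has the integrable derivative $\langle g,\dot z\rangle$. So it is bounded.

\smallskip
\noindent{\bf The rate of collapse.}
Let $d(z)=(\sum|x_i-x_j|^{-2})^{-1/2}$, summed over the pairs inside clusters. This function is Lipschitz, and $d\le Cr$. We claim that
\begin{equation}\label{force}
\|\nabla W\|\ge c\,d^{-2}.
\end{equation}
If not, scaling gives configurations with $d=1$ and $\nabla W\to0$. Along a subsequence, each cluster splits into groups of bounded diameter which recede from each other. Some group has at least two particles. After translation it converges to an equilibrium, contrary to Assumption~\ref{as}(i).

The vector field $Y=d^3\nabla W$ has a bounded derivative, and $\|Y\|\le Cd$. Since $K\le C/d$, the function $\langle Y,\dot z\rangle$ tends to $0$ at $t=0$ and at all collisions. By \eqref{force} its derivative is at least $c/d-CK$ for small $t$. With $\mathcal K(t)=\int_0^tK$ we obtain
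\[
\int_0^td^{-1}\le Cr(t)\sqrt{K(t)}+C\mathcal K(t).
\]
Average this over $[t,2t]$ and use $r(t)^2\le2t\mathcal K(t)$. The result is
\begin{equation}\label{dK}
c\sqrt{t/\mathcal K(2t)}\le\int_0^td^{-1}\le C\mathcal K(2t).
\end{equation}
In particular $\mathcal K(t)\ge ct^{1/3}$.

The function $A=\langle z,\dot z\rangle=\frac12\frac d{dt}r^2$ is continuous, and $\dot A=K+h+\langle z,g\rangle=K+O(1)$. Its limit at $0$ is $0$, because $r^2=o(t)$. So $A=\mathcal K+O(t)\ge ct^{1/3}$. Hence $\dot r>0$ and $r\ge ct^{2/3}$.

Put $v=r^{1/2}\dot r$ and $n=z/r$. Then
\[
\tfrac d{dt}\tfrac12v^2=\dot r\,\big(\tfrac12r^2\|\dot n\|^2+O(1)\big).
\]
Thus $v$ has a finite limit $v_0$ as $t\downarrow0$, and $v_0>0$ by the lower bound on $r$. It follows that $r\sim(\frac32v_0t)^{2/3}$, that $\mathcal K\le Ct^{1/3}$, and that $\int_0t\|\dot n\|^2dt<\infty$. The oscillation of $n$ on $[t/2,t]$ therefore tends to $0$. By \eqref{dK}, this interval contains a time at which $d(n)=d(z)/r\ge c$. We conclude that $d(n)\ge c/2$ for all small $t$.

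So there are no collisions for small $t>0$. Some cluster has at least three particles, since otherwise Lemma~\ref{binary} would continue the solution.

\smallskip
\noindent{\bf Convergence of the shape.}
We use McGehee's variables \cite{Mc}. Put $\sigma=r^{1/2}$ and $\pi=\sigma\dot z$, so that $v=\langle n,\pi\rangle$. Let a prime denote $\sigma^3d/dt$. The new time tends to $-\infty$ as $t\downarrow0$, and
\begin{equation}\label{mcg}
\begin{gathered}
\sigma'=\tfrac12v\sigma,\qquad n'=\pi-vn,\qquad\pi'=\tfrac12v\pi+\nabla W(n)+\sigma^4g,\\
y'=\sigma^3\dot y,\qquad(\dot y)'=\sigma^3g_0 .
\end{gathered}
\end{equation}
This system is smooth across $\sigma=0$. Let $B$ be the gradient of $W$ on the unit sphere, at $n$. The energy relation $v^2+\|n'\|^2=2W(n)+2rh$ gives
\[
v'=\tfrac12\|n'\|^2+O(r),\qquad n''=-\tfrac12vn'+B-\|n'\|^2n+O(r^2).
\]
As $n'$ is square integrable and $n''$ is bounded, $n'\to0$. Hence $W(n)\to\frac12v_0^2$.

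Define
\[
\mathcal E=v-v_0+\epsilon\langle B,n'\rangle+C_1r,\qquad\mathcal N^2=\|n'\|^2+\|B\|^2+r .
\]
For small $\epsilon$ and large $C_1$ we have $\mathcal E'\ge c\mathcal N^2$. Since $\mathcal E\to0$ at $-\infty$, it is positive. The \L ojasiewicz inequality on the compact set $\{d(n)\ge c/2\}$ gives $|W(n)-\frac12v_0^2|^\theta\le C\|B\|$ for small $t$, with some $\theta\in[\frac12,1)$. With the energy relation this implies $\mathcal E^\theta\le C\mathcal N$, and so $(\mathcal E^{1-\theta})'\ge c\mathcal N$. Thus $\mathcal N$ is integrable. The orbit converges to a rest point of \eqref{mcg} with
\begin{equation}\label{rest}
\sigma=0,\qquad\pi=vn,\qquad v>0,\qquad\nabla W(n)=-\tfrac12v^2n .
\end{equation}

\smallskip
\noindent{\bf Two constraints.}
Consider any rest point \eqref{rest}. Each cluster is a central configuration with $\lambda=\frac12v^2$. By Assumption~\ref{as}(ii), the Hessian of $W$ at $n$ has a unit eigenvector $e$ with eigenvalue $\lambda_1<-\frac12v^2$. It is orthogonal to $n$, which has eigenvalue $v^2$. Under the linearized flow, $\langle e,\delta n\rangle$ and $\langle e,\delta\pi\rangle$ solve a closed system with matrix
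\[
\begin{pmatrix}-v&1\\ \lambda_1&v/2\end{pmatrix}.
\]
Its trace is negative and its determinant is positive. Both linear forms therefore vanish on the centre-unstable subspace.

The centre-unstable manifold theorem \cite{Va} gives a $C^1$ manifold, tangent to this subspace, which contains every point whose backward orbit stays in a small neighbourhood of the rest point. There are $C^1$ functions $f_1,f_2$ vanishing on this manifold whose differentials at the rest point are those of $\langle e,n\rangle$ and $\langle e,\pi\rangle$.

After multiplication by $\sigma$, the Poisson brackets of $\sigma,n,\pi,y,\dot y$ extend smoothly to $\sigma=0$. Moreover
\[
\sigma\{\langle e,n\rangle,\langle e,\pi\rangle\}=1-\langle e,n\rangle^2 .
\]
So, in a smaller neighbourhood, $\{f_1=f_2=0,\ \sigma>0\}$ is a symplectic submanifold of $\Gamma$ of codimension two.

Countably many such neighbourhoods cover the rest points \eqref{rest}, for all the partitions which occur. Let $\Sigma_1,\Sigma_2,\dots$ be the corresponding submanifolds. Every $\omega\in\mathcal S$ satisfies $\Phi_t(\omega)\in\Sigma_l$ for some $l$ and some rational $t$. The proposition now follows from (R2).
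\end{proof}

\section{The limit set}

\begin{prop}\label{dense}
Let $T>0$. Every non-empty open set $O\subset\Gamma$ contains a state whose solution of \eqref{newton} exists on $[0,T]$.
\end{prop}

The idea is that Coulomb singularities are small in the symplectic sense. At distance $\epsilon$ from a collision the momenta are of order $\epsilon^{-1/2}$, so the action involved is of order $\epsilon^{1/2}$. The set $O$ carries a fixed amount of action. Its image under the flow of $\mathcal H$ must therefore keep a rigid part away from all collisions. By \eqref{virial}, the orbits ending there cannot have come close to a non-collision singularity. Being rigid, this part cannot lie in the negligible set $\mathcal S$. Singularities of Hamiltonians are removed in a similar spirit by Humili\`ere \cite{Hu} and Viterbo \cite{Vi}.

The precise tool is the notion of a \emph{$\delta$-carrier}, defined in Appendix~\ref{app}. We use only Lemmas~\ref{carrier} and~\ref{length} from there.

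\begin{proof}
Suppose that $O$ contains no such state.

\smallskip
\noindent{\bf The carriers.}
Pick $(x^0,p^0)\in O$. Trivialize $P$ over a small ball around $x^0$, with fibre angles $\theta_{ij}$. Then $\vartheta_{ij}-2d\theta_{ij}$ is a smooth form on the ball. Let $f\ge0$ be a smooth function of $x$, compactly supported in the ball, with small gradient and with $\max f=2\delta>0$. Put
\[
\eta_\mu=\langle p^0,dx\rangle+2\mu\sum d\theta_{ij}.
\]
Let $A_\mu^0\subset T^*P$ be the union of the graphs of $\eta_\mu$ and $\eta_\mu-df$ over $\supp f$. On this set all $\mu_{ij}=\mu$. For small $\mu>0$ its states $(x,p)$ lie in a fixed compact subset of $O$, and $|\mathcal H|\le C$.

Let $A_\mu$ be the image of $A^0_\mu$ under the flow of $\mathcal H$ at time $T$. The orbits involved fill a compact set, outside which $\mathcal H$ may be cut off. By Lemma~\ref{carrier}, $A_\mu$ is a $\delta$-carrier. Let $\ell_\mu$ be its function from Lemma~\ref{length}.

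\smallskip
\noindent{\bf Moving away from the collisions.}
Give $P$ the metric whose dual norm is $(\|p\|^2+\sum\mu_{ij}^2)^{1/2}$. By conservation of energy, the covectors in $A_\mu$ have norm at most
\[
\beta=C\Big(1+\sum_{i<j}|x_i-x_j|^{-1/2}\Big).
\]
By Lemma~\ref{length}(a) there is a point of $P$, lying over some $x$, at which $\ell_\mu\ge\delta_1$. Here $\delta_1>0$ does not depend on $\mu$.

Choose a unit vector $e\in\R^3$ parallel to no $x_i-x_j$, and consider the path $x_j(s)=x_j+sje$, $0\le s\le\epsilon$. It stays in $X$, and $|x_i(s)-x_j(s)|\ge|s-s_{ij}|$ for some real numbers $s_{ij}$. The integral of $\beta$ along its horizontal lift is thus at most $C\sqrt\epsilon$. Also, for some $s\in[0,\epsilon]$ all distances are at least $\epsilon/N^2$. Fix $\epsilon$ small, independently of $\mu$. Lemma~\ref{length}(b) then gives points $y_\mu\in P$ with $\ell_\mu(y_\mu)\ge\delta_1/2$ at which all distances are at least $\epsilon/N^2$.

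\smallskip
\noindent{\bf Bounded action.}
Consider $\mu$-solutions which start in $A_\mu^0$ and whose mutual distances at time $T$ have a common positive lower bound. Then $\|\dot x(T)\|\le C$, and \eqref{virial} gives
\[
\int_0^T\|\dot x\|^2dt\le C+C\|x(T)\|\le C+C\Big(\int_0^T\|\dot x\|^2dt\Big)^{1/2}.
\]
Hence, uniformly in $\mu$,
\begin{equation}\label{action}
\int_0^T\|\dot x\|^2dt\le C,\qquad\|x(T)\|\le C .
\end{equation}
By Lemma~\ref{length}(a), $A_\mu$ has a point over $y_\mu$. So the $y_\mu$ lie in a compact subset of $P$, and they converge along some sequence $\mu_n\downarrow0$. Let $\Lambda\subset T^*P$ be the set of accumulation points of sequences whose $n$th term lies in $A_{\mu_n}$. By Lemma~\ref{length}(c), $\Lambda$ is not negligible.

\smallskip
\noindent{\bf The contradiction.}
A point of $\Lambda$ has all $\mu_{ij}=0$ and determines a state $\omega\in\Gamma$. Follow its regularized solution backwards.

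Suppose that $t_*<-T$. By (R1), the position at time $-T$ is a limit of initial positions of our $\mu_n$-solutions, so it lies in $X$. Again by (R1), $\Phi_T(\omega)\in O$. By (R2), some nearby state has a solution without collisions on $[-T,0]$ which starts in $O$. We have assumed that this does not happen.

Thus $t_*\ge-T$. By (R1), \eqref{action} and Fatou's lemma, $\omega\in\mathcal S$. In each local trivialization of $P$, the set $\Lambda$ therefore lies in the product of $\mathcal S$ and the cotangent bundle of the torus. So $\Lambda$ is negligible by Proposition~\ref{multiple}, a contradiction.
\end{proof}

\appendix
\section{Auxiliary results from sheaf theory}\label{app}

Sheaves are complexes of sheaves of vector spaces over a field $\mathbf k$, and $\MS$ is the microsupport. We use three standard facts.
\begin{itemize}
\item[(S1)] Let $F$ be a bounded sheaf on $\R^d\times\R$ with $\MS(F)\subset\{(y,a;\xi,\alpha):|\xi|\le b\alpha\}$, and put $\gamma=\{a\le-b|y|\}$. For convex open $\Omega$, the restriction $H^*(\Omega+\gamma;F)\to H^*(\Omega;F)$ is an isomorphism \cite[\S3.5 and Proposition~5.2.3]{KS}.
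\item[(S2)] The microsupports of $\bigoplus F_n$ and $\prod F_n$ lie in the closure of $\bigcup\MS(F_n)$ \cite[\S3]{GV}. If $\MS(F)$ lies in the zero section, the cohomology sheaves of $F$ are locally constant \cite[Proposition~5.4.5]{KS}.
\item[(S3)] The microsupport is involutive \cite[Definition~6.5.1 and Theorem~6.5.4]{KS}. In particular, if two $C^1$ functions vanish on $\MS(F)$ near one of its points, their Poisson bracket vanishes at that point.
\end{itemize}
We need (S2) and (S3) for unbounded complexes; see \cite{RS,Gu} for the theory in that setting.

Let $M$ be a manifold, and put $\varrho(y,a;\xi,\alpha)=(y,\xi/\alpha)$ on $\{\alpha>0\}\subset T^*(M\times\R)$. Tamarkin's category $\mathcal D(M)$ consists of the bounded sheaves on $M\times\R$ which are fixed by convolution with $\mathbf k_{[0,\infty)}$; see \cite{Ta,GS,AI}. Each object has natural morphisms $\tau_c(F)$, $c\ge0$, to its translates by $c$ in $a$. They compose additively and induce maps $F_{(y,a)}\to F_{(y,a-c)}$ of stalks. In the situation of (S1), these maps are given by restriction.

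We call a compact set $A\subset T^*M$ a \emph{$\delta$-carrier} if there is an $F\in\mathcal D(M)$ with
\[
\MS(F)\subset\overline{\varrho^{-1}(A)},\qquad\tau_\delta(F)\ne0,\qquad\tau_{3\delta}(F)=0 .
\]

\begin{lemma}\label{carrier}
Let $\eta$ be a closed one-form on an open set $M'\subset M$, with cyclic group of periods. Let $0\le f\in C_c^\infty(M')$ have maximum $2\delta>0$. Then the union of the graphs of $\eta$ and $\eta-df$ over $\supp f$ is a $\delta$-carrier. So is its image under any compactly supported Hamiltonian flow.
\end{lemma}

\begin{proof}
Write $\eta=-d\varphi$ on the cyclic cover defined by the periods. Let $F$ be the direct image with proper supports of $\mathbf k_{\{\varphi\le a<\varphi+f\}}$. Locally it is a direct sum of translates of that sheaf, which is the kernel of $\mathbf k_{\{a\ge\varphi\}}\to\mathbf k_{\{a\ge\varphi+f\}}$. This gives the microsupport. The morphism $\tau_c$ is non-zero on some stalk if $c<2\delta$, and it vanishes if $c>2\delta$.

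By the theorem of Guillermou, Kashiwara and Schapira \cite{GKS}, a compactly supported Hamiltonian flow acts on $\mathcal D(M)$ by equivalences. They commute with translations and with $\tau_c$, and they move $A$ by the flow; see \cite{GS,AI}. This proves the last claim.
\end{proof}

Given a carrier and its sheaf $F$, let $\ell(y)$ be the supremum of the $c$ for which $\tau_c$ is non-zero on the cohomology of some stalk over $y$. Put $\ell(y)=0$ if there is no such $c$.

\begin{lemma}\label{length}
Let $M$ be Riemannian, and let $\beta>0$ be a continuous function on $M$. Consider $\delta$-carriers contained in $\{|\xi|\le\beta\}$.
\begin{enumerate}
\item[(a)] The function $\ell$ vanishes off the projection of the carrier. At some point $\ell\ge\delta/(\dim M+3)$.
\item[(b)] For any path from $y$ to $y'$, the difference $|\ell(y)-\ell(y')|$ is at most twice the integral of $\beta$ along the path.
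\item[(c)] Let $A_n$ be such carriers. Suppose that $y_n\to y$ and $\inf\ell_n(y_n)>0$. Then $\Lambda=\bigcap_l\overline{\bigcup_{n\ge l}A_n}$ is not negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim holds because $F$ vanishes there. For the second we use the ghost lemma (compare \cite{Ch}). Call a morphism a \emph{ghost} if it is zero on all cohomology sheaves. If the cohomology sheaves of a bounded complex $E$ have injective dimension at most $j$, then any composition of $j+1$ ghosts ending in $E$ is zero.

To see this, embed each $H^i(E)$ in an injective sheaf $I^i$. This gives a morphism $E\to\bigoplus I^i[-i]$. Ghosts into the latter complex vanish, so every ghost into $E$ factors through the fibre $E'$ of this morphism. If $j=0$ we can take $E'=0$. Otherwise the cohomology sheaves of $E'$ have injective dimension at most $j-1$, and induction applies.

On $M\times\R$ all injective dimensions are at most $\dim M+2$ \cite[Proposition~3.2.2 and Exercise~II.10]{KS}. As $\tau_\delta\ne0$, the morphism $\tau_{\delta/(\dim M+3)}$ is not a ghost.

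(b) Work in a coordinate ball over which $|\xi|\le b$ on the carrier. Pull $F$ back by a $1$-Lipschitz diffeomorphism of $\R^d$ onto the ball which is the identity near its centre. Then (S1) applies. It gives transitive restriction maps from the stalk cohomology at a point $q$ to that at any point of $q+\gamma$. So $\tau_c$ over $y$ factors through $\tau_{c-2b|y-y'|}$ over $y'$, whenever this index is non-negative. Hence $|\ell(y)-\ell(y')|\le2b|y-y'|$ near the centre. In small normal charts $b$ can be taken arbitrarily close to $\beta$, and (b) follows.

(c) By (b) there is a $c>0$ with $\ell_n(y)>c$ for large $n$. After shifting $F_n$ in degree and translating it in $a$, there are germs $s_n\in H^0(F_n)_{(y,0)}$ with $\tau_cs_n\ne0$. Take a chart as in (b), a small ball $D$ around $y$ of radius $\epsilon<c/b$, and put $\Omega=D\times(-\infty,-b\epsilon)$. By (S1), $s_n$ defines a class in $H^0(\Omega;F_n)$. Its germ at $q=(y,-c)$ is non-zero. It vanishes on the translate $\Omega-(0,3\delta)$, because $\tau_{3\delta}s_n=0$.

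As in Guillermou's proof of the Gromov--Eliashberg theorem \cite{Gu}, let $F_\infty$ be the cone of $\bigoplus F_n\to\prod F_n$. The family $(s_n)$ gives a section of $H^0(F_\infty)$ over $\Omega$ which vanishes on $\Omega-(0,3\delta)$. Its germ at $q$ is non-zero. Otherwise the germ of $(s_n)$ would come from $\bigoplus H^0(F_n)_q$, and all but finitely many $s_n$ would vanish at $q$. So $H^0(F_\infty)$ is not locally constant on $\Omega$. By (S2), the set $S$ of non-zero covectors in $\MS(F_\infty)$ is non-empty.

Omitting finitely many $F_n$ does not change $F_\infty$. By (S2) and the bound $|\xi|\le\beta\alpha$, we therefore have $S\subset\varrho^{-1}(\Lambda)$.

Suppose that $\Lambda$ is negligible. Cover it by countably many compact pieces of symplectic submanifolds of codimension two. The set $S$ is locally compact. By Baire's theorem, some non-empty open part of $S$ lies over one piece. There $S$ is contained in a set $\{f_1\circ\varrho=f_2\circ\varrho=0\}$ with
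\[
\{f_1\circ\varrho,f_2\circ\varrho\}=\alpha^{-1}\{f_1,f_2\}\circ\varrho\ne0 .
\]
This contradicts (S3).
\end{proof}

\end{document}
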